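\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\dd}{\mathfrak d}
\newcommand{\Sb}{\overline{\Sigma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vfi}{\varphi}
\newcommand{\g}{\mathbf g}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{cor}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{rmq}[Th]{Remark}

\title[Regularity and local law for heavy tailed matrices]{Regularity of the density and local law for heavy tailed random matrices, deformed and band cases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60B20; secondary 60E07, 30C80}
\keywords{Heavy tailed random matrices, variance profile, regularization, local law, Schwarz--Pick lemma}

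\begin{document}

\begin{abstract}
When the entries of a symmetric random matrix have a tail of index $\alpha\in(0,2)$, its limiting spectral measure is described by a fixed point equation. We study this equation on the real line. In the band case, where the entries are multiplied by a profile, we prove that the limiting density is analytic and strictly positive outside the origin, so that it has neither edges nor cusps there. This includes covariance matrices. In the deformed case, where a diagonal matrix is added, we prove that the density is smooth and strictly positive on the whole line. Both statements contain a conjecture of Ben Arous and Guionnet. We then show that, for every $\alpha$ and at all these energies, the density gives the number of eigenvalues in intervals of length $(\log N)^4/N$, with exponentially small probability of error. The law of the entries is symmetric and may be discrete. If it has a suitable absolutely continuous part and the profile has finitely many blocks, it is enough that the length be large compared with $1/N$.
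\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Once the spectral measure of a large random matrix is known to converge, two questions arise: how regular is the limit, and on how short an interval does it still count the eigenvalues? For independent entries with light tails, both are well understood. With a variance profile, and under mild assumptions on it, the density is carried by finitely many intervals and vanishes at square root edges and cubic root cusps \cite{AEK}. For Wigner matrices, the semicircle law remains valid in the bulk as long as the interval contains many eigenvalues \cite{ESY}.

We consider here entries with infinite variance. Let $(x_{ij})_{i\le j}$ be independent copies of a real random variable $x$, let $x_{ji}=x_{ij}$, and suppose that
\begin{equation}\label{tail}
u\mapsto\Pp(|x|\ge u)\ \text{ is regularly varying at infinity with index }-\alpha,\qquad 0<\alpha<2 .
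\end{equation}
With $a_N=\inf\{u:\Pp(|x|\ge u)\le 1/N\}$, we are interested in the $N\times N$ matrices
\begin{equation}\label{model}
H_{ij}=a_N^{-1}\sigma_{ij}x_{ij}+d_i1_{i=j},
\end{equation}
where $(\sigma_{ij})$ is a symmetric profile and the $d_i$ are real. We speak of the \emph{deformed case} when $\sigma_{ij}=1$, and of the \emph{band case} when $d_i=0$. Their intersection consists of the L\'evy matrices of Cizeau and Bouchaud \cite{CB}.

For L\'evy matrices, Ben Arous and Guionnet \cite{BAG} proved that the spectral measure converges to a law $\mu_\alpha$, which has a smooth density outside a compact set of capacity zero. They conjectured \cite[Remark 1.7]{BAG} that this set is empty or reduced to the origin. Belinschi, Dembo and Guionnet \cite{BDG} showed that it is finite and that the density is bounded; see also \cite{BCC}. They also found the limit for the general model \eqref{model}, about which less is known. For a step profile, and in particular for covariance matrices, they obtained a density which is continuous outside the origin and analytic near infinity. For a general profile they obtained a density which is bounded away from the origin.

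The second question was taken up by Bordenave and Guionnet \cite{BG1} for L\'evy matrices with stable entries. Outside a finite set of energies, they reached intervals of length $N^{-\varrho}(\log N)^2$, where $\varrho\le1/2$, and $\varrho=\alpha/(2+3\alpha)$ for $\alpha\le 1$. Small energies are studied in \cite{BG2}. Aggarwal, Lopatto and Yau \cite{ALY} controlled the resolvent down to the scale $N^{-1+\eps}$, and proved delocalization and GOE statistics, for $1<\alpha<2$ at nonzero energies and for all but countably many $\alpha$ at small energies. Their entries are finite variance perturbations of stable variables. Bounds on individual resolvent entries cannot be expected in the rest of the spectrum: for $\alpha<1$ there is a localized phase, see \cite{BG1,ABL}.

We shall therefore ask whether the matrices \eqref{model} have the following two properties.

\smallskip
(P1) \emph{Except possibly at the origin, the limiting density is smooth and does not vanish.}

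\smallskip
(P2) \emph{At all these energies, whatever the behaviour of the eigenvectors, this density counts the eigenvalues down to the scale $1/N$, up to logarithmic factors.}
\smallskip

The answer is positive in both cases and for every $\alpha\in(0,2)$. Section \ref{sec:density} is about (P1). In the deformed case the density is $C^\infty$ and positive on all of $\R$ (Theorem \ref{thD}). In the band case it is analytic and positive on $\R\setminus\{0\}$, for every nonzero profile allowed in \cite{BDG} (Theorem \ref{thB}). Thus the edges and cusps of \cite{AEK} disappear, and the exceptional set of \cite{BAG} is empty. Going from an interior fixed point to regularity by the Schwarz lemma and the implicit function theorem is an argument used for free convolution by Belinschi, Benaych-Georges and Guionnet \cite[Theorem 3.1]{BBG}, and hyperbolic contraction was applied to systems of self-consistent equations in \cite{HRS}. What has to be shown here is that the contraction persists on the real line, uniformly in the profile.

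Property (P2) is proved in Section \ref{sec:local}, for all symmetric laws satisfying \eqref{tail}. Theorem \ref{thL} applies to intervals $I$ of length at least $(\log N)^4/N$, with a probability of error which is exponentially small in $N|I|$. Under a lower bound on the density of $x$, satisfied by stable, Student and Pareto laws, the restriction on the length disappears. The proof never bounds the diagonal entries of the resolvent, but only their expectations with respect to one row. Concentration is deduced from these by a variant of Chatterjee's method \cite{Ch}.

\section{Prerequisites in complex analysis and on heavy tailed matrices}

Throughout the paper,
$$\beta=\alpha/2,\qquad \theta=\beta\pi/2,\qquad \gamma=(1+\beta)/2 .$$
Powers are principal, and $\C^+$ is the open upper half-plane. The letters $c,C$ stand for positive constants which may change from line to line.

\subsection{Analytic self-maps of a sector}
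Let $\Sigma=\{y\neq0:|\arg y|<\theta\}$. Its closure $\Sb$ is a convex cone, bounded by the rays $\Sigma_\pm=e^{\pm i\theta}[0,\infty)$. We shall often use that
\begin{equation}\label{cone}
\Re y\ge|y|\cos\theta,\qquad y\in\Sb .
\end{equation}
Set $\dd(y)=\beta|y|\cos(\beta^{-1}\arg y)$ on $\Sb$. This function is positive on $\Sigma$ and vanishes on the two rays.

\begin{lem}\label{SP}
{\rm(i)} The function $\dd$ is concave and homogeneous of degree one. Hence $\dd(\int f)\ge\int\dd(f)$ for every integrable $f$ with values in $\Sb$.

{\rm(ii)} If $f:\Sigma\to\Sigma$ is analytic, then $|f'(y)|\dd(y)\le\dd(f(y))$, and the inequality is strict unless $f$ is an automorphism.

{\rm(iii)} If moreover $f$ is not the identity, it has at most one fixed point in $\Sigma$, and $f'\ne1$ at this point.
\end{lem}

\begin{proof}
In polar coordinates $\dd=rh(a)$ with $h+h''=(\beta-\beta^{-1})\cos(a/\beta)\le0$, which gives (i). The map $y\mapsto y^{1/\beta}$ sends $\Sigma$ onto the right half-plane, and the hyperbolic metric pulls back to $|dy|/\dd(y)$. So (ii) and (iii) are the Schwarz--Pick lemma and its equality case.
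\end{proof}

\subsection{The functions $F_p$}
Let $\mathcal D$ be the set of pairs $(w,y)\ne(0,0)$ with $\Im w\ge0$ and $y\in\Sb$. For $0<p\le1$, and for $\Im w>0$ or $y\ne0$, put
\begin{equation}\label{Fp}
F_p(w,y)=\frac1{\Gamma(p)}\int_0^\infty t^{p-1}e^{itw-t^\beta y}\,dt,\qquad \vfi=\Gamma(1-\beta)F_\beta .
\end{equation}
These functions are analytic in $y\in\Sigma$ and $C^\infty$ on $\R\times\Sigma$. Their derivatives are bounded uniformly in $w$ when $y$ stays in a compact subset of $\Sigma$. A change of variable for $-iw>0$, followed by analytic continuation, gives
\begin{equation}\label{entire}
F_p(w,y)=\frac{(-iw)^{-p}}{\Gamma(p)}\int_0^\infty t^{p-1}\exp\big(-t-t^\beta(-iw)^{-\beta}y\big)\,dt .
\end{equation}
The right hand side is entire in $y$, and analytic in $w$ outside $-i[0,\infty)$. In particular it defines $F_p(w,0)$ for real $w\neq0$, and $F_p$ is continuous on $\mathcal D$.

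\begin{lem}\label{phi}
Let $(w,y)\in\mathcal D$.

{\rm(i)} We have $\vfi(w,y)\in\Sb$ and $c\le(|w|^\beta+|y|)\,|\vfi(w,y)|\le C$.

{\rm(ii)} If $\vfi(w,y)\in\Sigma_\pm$, then $w$ is real, $\pm w\ge0$, and $y\in\Sigma_\mp$.

{\rm(iii)} We have $\Re F_1(w,y)\ge0$, with strict inequality if $y\in\Sigma$.
\end{lem}

\begin{proof}
Let $S$ be the positive stable variable with $\E e^{-uS}=e^{-u^\beta}$ for $\Re u\ge0$. Its density is bounded, and positive on $(0,\infty)$. If $y\in\Sigma$, Fubini's theorem gives
\begin{equation}\label{stable}
F_p(w,y)=\E\,(-iw+Sy^{1/\beta})^{-p}.
\end{equation}
This proves (iii). For $p=\beta$ the formula holds on all of $\mathcal D$. This is clear for $y=0$, and for $y\ne0$ it follows by continuity, since $\sup_{s\in\C}\E|S-s|^{-\gamma}<\infty$ provides uniform integrability.

The variable under the expectation belongs to $\Sb\setminus\{0\}$, hence so does $\vfi$, by \eqref{cone}. The bounds in (i) now follow from compactness and from $\vfi(\lambda w,\lambda^\beta y)=\lambda^{-\beta}\vfi(w,y)$, $\lambda>0$. Finally, $\vfi\in\Sigma_\pm$ forces $-iw+sy^{1/\beta}\in\mp i[0,\infty)$ for all $s>0$. Letting $s$ tend to $0$ and to $\infty$ gives (ii).
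\end{proof}

\subsection{The limiting measures}
Let $\mathcal F_\alpha$ be the class of profiles $\sigma$ on $[0,1]^2$ defined in \cite[Section 1]{BDG}. It contains the symmetric step functions and the symmetric continuous functions. All we need to know about it is that $s=|\sigma|^\alpha$ is symmetric and measurable, and that
$$r(u)=\int_0^1s(u,v)\,dv$$
is essentially bounded. The following statement is \cite[Theorem 1.12]{BDG}.

\begin{Th}\label{thBDG}
Let $\sigma\in\mathcal F_\alpha$, and let $\nu$ be a probability measure with finite second moment. In \eqref{model}, take $\sigma_{ij}=\sigma(i/N,j/N)$, and take the $d_i$ independent with law $\nu$, independent of the $x_{ij}$. Then the mean spectral measure of $H$ converges to a probability measure $\mu^{\sigma,\nu}$. There is an analytic map $z\mapsto y(z)$ from $\C^+$ to $L^\infty([0,1])$, whose values are $\Sb$-valued functions, such that
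\begin{align}
y_u(z)&=\iint s(u,v)\,\vfi(z-a,y_v(z))\,d\nu(a)\,dv,\label{sce}\\
m(z):=\int\frac{d\mu^{\sigma,\nu}(t)}{t-z}&=i\iint F_1(z-a,y_v(z))\,d\nu(a)\,dv.\label{m}
\end{align}
\end{Th}

To recover the notation of \cite{BDG}, write $y=e^{i\theta}\widehat X$ and use \eqref{entire}. Equation \eqref{sce} is stated there for large $\Im z$, and extends to $\C^+$ by analyticity. We write $\mu^\sigma=\mu^{\sigma,\delta_0}$; this measure is symmetric \cite[Theorem 1.7]{BDG}. The law $\mu_\alpha$ is $\mu^{1,\delta_0}$. Recall that if $m$ extends continuously to an open real interval, the measure has density $\pi^{-1}\Im m$ there.

\subsection{Regular variation}
Let $\xi=x/a_N$. We shall use the following consequences of Karamata's theorem and Potter's bounds, see \cite[Chapter 1]{BGT}. For fixed $R>0$,
\begin{equation}\label{rv1}
N\Pp(|\xi|\ge R)\to R^{-\alpha},\qquad \sup_NN\,\E[\xi^21_{|\xi|\le R}]<\infty .
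\end{equation}
Uniformly on bounded subsets of $\{\Re u\ge0\}$,
\begin{equation}\label{rv2}
N\,\E[1-e^{-u\xi^2}]\to\Gamma(1-\beta)u^\beta .
\end{equation}
For fixed $\beta_1\in(\beta,\gamma)$ and all $u\ge1$,
\begin{equation}\label{rv3}
N\,\E\min(2,u\xi^2)\le Cu^{\beta_1}.
\end{equation}
If $r\le1$ and $ra_N$ is large enough, then for $J$ equal to $[1,\frac65]$ or $[\frac95,2]$,
\begin{equation}\label{rv4}
N\Pp(|\xi|\in rJ)\ge cN\Pp(|\xi|\ge r)\ge c'r^{-\beta}.
\end{equation}
Note also that $a_N/\sqrt N\to\infty$.

\section{The limiting density}\label{sec:density}

By Lemma \ref{phi}(ii), $\vfi$ can send a boundary ray of $\Sigma$ to the opposite one, but never to itself. This keeps the solution of \eqref{sce} inside the sector when $z$ becomes real. We begin with the deformed case, where the equation is scalar.

\subsection{The deformed case}

\begin{Th}\label{thD}
For every probability measure $\nu$ with finite second moment, $\mu^{1,\nu}$ has a strictly positive $C^\infty$ density on $\R$. This density is analytic outside the support of $\nu$.
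\end{Th}

\begin{proof}
Here $y_u(z)=y(z)$ does not depend on $u$, and is a fixed point of
$$f_z(y)=\int\vfi(z-a,y)\,d\nu(a).$$
We claim that, whenever $\Im z\ge0$,
\begin{equation}\label{claim}
f_z\text{ has at most one fixed point in }\Sb\setminus\{0\};\text{ it lies in }\Sigma,\text{ and }f_z'\ne1\text{ there.}
\end{equation}
Indeed, suppose that $y=f_z(y)\in\Sigma_\pm$. These rays are extreme in $\Sb$, so $\vfi(z-a,y)\in\Sigma_\pm$ for $\nu$-almost every $a$. By Lemma \ref{phi}(ii), $y\in\Sigma_\mp$, that is $y=0$. The same lemma shows that $f_z$ maps $\Sigma$ into itself and tends to zero at infinity. It is thus not the identity, and Lemma \ref{SP}(iii) proves the claim.

From Lemma \ref{phi}(i) we get $|y(z)|\le C/|y(z)|$, and then
\begin{equation}\label{apriori}
|y(z)|\le C,\qquad \Re y(z)\ge c\int\frac{d\nu(a)}{1+|z-a|^\beta}.
\end{equation}
Consequently, as $z\to E\in\R$, each limit point of $y(z)$ is a nonzero fixed point of $f_E$. By \eqref{claim}, $y$ extends continuously to $\R$, with $y(E)\in\Sigma$ and $f_E'(y(E))\neq1$. The map $(E,y)\mapsto f_E(y)$ is $C^\infty$ on $\R\times\Sigma$, so $y$ is $C^\infty$ on $\R$ by the implicit function theorem. By \eqref{m}, $\mu^{1,\nu}$ has the $C^\infty$ density
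$$\frac1\pi\int\Re F_1(E-a,y(E))\,d\nu(a),$$
which is positive by Lemma \ref{phi}(iii). If $E$ is outside the support of $\nu$, \eqref{entire} shows that $f_z(y)$ and $\int F_1(z-a,y)d\nu(a)$ are analytic in $(z,y)$ near $(E,y(E))$. The analytic implicit function theorem gives the last assertion.
\end{proof}

Taking $\nu=\delta_0$, we obtain the conjecture of \cite{BAG} in its stronger form.

\begin{cor}
For every $\alpha\in(0,2)$, the density of $\mu_\alpha$ is strictly positive and $C^\infty$ on $\R$, and analytic on $\R\setminus\{0\}$.
\end{cor}

\begin{rmq}
This density is not analytic at the origin. Otherwise $m$ would extend analytically near $0$. An integration by parts in \eqref{Fp} gives $y^2=(1+zm)\Gamma(1-\beta)/\Gamma(1+\beta)$, so $y$ would extend too, and $\zeta=-izy^{-1/\beta}$ would be a local coordinate. On the positive imaginary axis $y$ and $\zeta$ are positive, and
$$-iy^{1/\beta}m=\int_0^\infty e^{-\zeta t-t^\beta}dt .$$
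The $k$-th right derivative of this integral at $\zeta=0$ has modulus $\beta^{-1}\Gamma((k+1)/\beta)$. Its Taylor series therefore diverges, a contradiction.
\end{rmq}

\subsection{The band case}

\begin{Th}\label{thB}
Let $\sigma\in\mathcal F_\alpha$ be different from zero on a set of positive measure. Then the restriction of $\mu^\sigma$ to $\R\setminus\{0\}$ has an analytic and strictly positive density.
\end{Th}

No irreducibility is assumed, and $r(u)$ may come arbitrarily close to zero. The values $y_u$ can then approach the vertex of the sector, and we need a strict form of the Schwarz--Pick inequality which is uniform there.

Fix a compact interval $K\subset(0,\infty)$ and let $Q=K+i[0,1]$. For $z\in Q$ and $y\in L^\infty$, set
$$\Phi_z(y)_u=\int_0^1s(u,v)\vfi(z,y_v)\,dv .$$
By Lemma \ref{phi}(i), $\vfi$ is bounded on $Q\times\Sb$. Hence there is $R$, depending only on $\alpha$, $K$ and an upper bound for $r$, such that $\|\Phi_z(y)\|_\infty\le R$ for all $\Sb$-valued $y$. On the compact set $Q\times\{y\in\Sb:|y|\le R\}$ the function $\vfi$ avoids $\Sigma_-$, by Lemma \ref{phi}(ii). So $|\vfi|\ge c$ and $\arg\vfi\ge-\theta+\eps_0$ on this set, for some $\eps_0\in(0,\theta)$. Let
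$$\Delta=\{te^{ia}:\ 0\le t\le R,\ -\theta+\eps_0\le a\le\theta\}.$$
This set is convex, and we have shown that for $\Sb$-valued $y$,
\begin{equation}\label{invariance}
\|y\|_\infty\le R\quad\Longrightarrow\quad\Phi_z(y)_u\in\Delta\ \text{ and }\ |\Phi_z(y)_u|\ge c\,r(u).
\end{equation}

\begin{lem}\label{strict}
There are $\kappa<1$ and $C$ such that, for $w\in Q$ and $y\in\Delta$,
$$|\partial_y\vfi(w,y)|\,\dd(y)\le\kappa\,\dd(\vfi(w,y)),\qquad |y|\le C\,\dd(\vfi(w,y)).$$
\end{lem}

\begin{proof}
By compactness it suffices to argue near each point of $Q\times\Delta$. At a point which is not in $K\times\{0\}$, Lemma \ref{phi}(ii) gives $\dd(\vfi)>0$. The ratio $|\partial_y\vfi|\dd(y)/\dd(\vfi)$ is then continuous near this point. It vanishes if $y\notin\Sigma$. If $y\in\Sigma$, it is smaller than one by Lemma \ref{SP}(ii), because the bounded map $\vfi(w,\cdot)$ is not an automorphism.

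Let now $(w,y)\to(E,0)$, with $E\in K$ and $y\ne0$. By \eqref{entire}, $\vfi(E,0)\in\Sigma_+\setminus\{0\}$ and $\partial_y\vfi(E,0)=-be^{2i\theta}$ with $b>0$. Therefore
$$\vfi(w,y)=\vfi(w,0)-be^{2i\theta}y+o(|y|).$$
The real linear form $\ell(y)=-\Im(e^{-i\theta}y)$ is nonnegative on $\Sb$, and $\dd/\ell\to1$ as the argument increases to $\theta$. Put $a=\theta+\arg y\in[\eps_0,\beta\pi]$, an interval on which $\sin a$ is bounded below. Since $\ell(\vfi(w,0))\ge0$, we find
$$\dd(\vfi(w,y))\ge(b+o(1))\,|y|\sin a .$$
This gives the second inequality. On the other hand,
$$|\partial_y\vfi(w,y)|\,\dd(y)=(b+o(1))\,|y|\,\beta\sin(a/\beta).$$
As $t^{-1}\sin t$ is strictly decreasing on $(0,\pi]$, the maximum of $\beta\sin(a/\beta)/\sin a$ on $[\eps_0,\beta\pi]$ is smaller than one. This gives the first inequality.
\end{proof}

Let $T$ be the derivative of $\Phi_z$ at a $\Delta$-valued function $y$:
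$$(Th)_u=\int_0^1s(u,v)\,\partial_y\vfi(z,y_v)h_v\,dv .$$
Lemmas \ref{SP}(i) and \ref{strict} imply
\begin{gather}
|h|\le\dd(y)\quad\Longrightarrow\quad|Th|\le\kappa\,\dd(\Phi_z(y)),\label{schur}\\
\int_0^1s(u,v)|y_v|\,dv\le C\,\dd(\Phi_z(y)_u).\label{inside}
\end{gather}

\begin{proof}[Proof of Theorem \ref{thB}]
By symmetry it is enough to work in the interior of $K$. Let $z\in Q$ and let $y$ be a $\Sb$-valued fixed point of $\Phi_z$. By \eqref{invariance}, $y$ is $\Delta$-valued and $r\le C|y|$. If $\|h\|_\infty\le1$, then $|Th|\le Cr\le C|y|$. Next, $|T^2h|\le C\dd(y)$ by \eqref{inside}, and $|T^{n+2}h|\le C\kappa^n\dd(y)$ by \eqref{schur}. Thus $1-T$ is invertible on $L^\infty$, and the norm of its inverse is bounded uniformly in $z\in Q$.

Differentiating $y(z)=\Phi_z(y(z))$, we see that $y'(z)$ is bounded on $K+i(0,1]$. So $y(z)$ extends continuously to $Q$, and $y(E)$ is a fixed point of $\Phi_E$ for $E\in K$. By \eqref{entire}, $(z,y)\mapsto\Phi_z(y)$ is analytic near $(E,y(E))$ in $\C\times L^\infty$. The implicit function theorem continues $y$, and hence $m$, analytically through $E$. The density
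$$\frac1\pi\int_0^1\Re F_1(E,y_u(E))\,du$$
is therefore analytic. Finally, by \eqref{inside} and the symmetry of $s$,
$$\int_0^1\dd(y_u(E))\,du\ge c\iint s(u,v)r(v)\,du\,dv=c\int_0^1r(v)^2dv>0 .$$
Hence $y_u(E)\in\Sigma$ on a set of positive measure, and Lemma \ref{phi}(iii) shows that the density is positive.
\end{proof}

\begin{cor}\label{cov}
For every $\alpha\in(0,2)$ and every ratio of the dimensions, the limiting density of heavy tailed covariance matrices, given in \cite[Theorem 1.10]{BDG}, is analytic and strictly positive on $(0,\infty)$.
\end{cor}

\begin{proof}
The nonzero eigenvalues of $XX^t$ are the squares of the positive eigenvalues of $\left(\begin{smallmatrix}0&X\\X^t&0\end{smallmatrix}\right)$. This is a band matrix whose profile has two blocks.
\end{proof}

For a ratio different from one, this example has an atom at zero. So the origin has to be excluded in Theorem \ref{thB}.

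\subsection{A result of stability}\label{sec:stab}
We now return to finite $N$, with deterministic $d_i$. Fix $\Lambda\ge1$ and a compact interval $K$. From now on, we assume one of the following.

\begin{itemize}
\item[(D)] $\sigma_{ij}=1$ and $|d_i|\le\Lambda$ for all $i,j$.
\item[(B)] $0\notin K$, and $d_i=0$, $0\le\sigma_{ij}\le\Lambda$, $N^{-1}\sum_k\sigma_{ik}^\alpha\ge1/\Lambda$ for all $i,j$.
\end{itemize}

Let $\mu$ be the measure of Theorem \ref{thBDG} associated with the step function $\sigma$ whose values on the squares of side $1/N$ are the $\sigma_{ij}$, and with $\nu=N^{-1}\sum_i\delta_{d_i}$. Write $s_{ij}=\sigma_{ij}^\alpha$, and let $\langle\,\cdot\,\rangle$ be the average over an index in $\{1,\dots,N\}$. Then $y(z)$ can be seen as a vector of $\Sb^N$, with equal coordinates in case (D), and
$$y=\Phi_z(y),\qquad\Phi_z(Y)_i=\frac1N\sum_js_{ij}\vfi(z-d_j,Y_j),\qquad \Im m(z)=\langle\Re F_1(z-d_j,y_j)\rangle .$$
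Constants may depend on $\Lambda$, $K$ and the law of $x$, but not on $N$, $(\sigma_{ij})$ or $(d_i)$.

\begin{propo}\label{stab}
Let $z=E+i\eta$, with $E\in K$ and $0<\eta\le1$.

{\rm(i)} We have $|y_i(z)|\le C$ and $\dd(y_i(z))\ge c$ for all $i$. In particular, $c\le\Im m(z)\le C$.

{\rm(ii)} For all $M,\delta>0$ there is $\eps>0$, independent of $z$, with the following property. Let $Y\in\Sb^N$, with equal coordinates in case {\rm(D)}, satisfy $|Y_i|\le M$ and $|Y_i|+\eta\ge1/M$ for all $i$. If $\|Y-\Phi_z(Y)\|_\infty\le\eps$, then $\|Y-y(z)\|_\infty\le\delta$.
\end{propo}

\begin{proof}
In case (D) we use compactness. Along a sequence of counterexamples, we may assume that $z$, $\nu$, $y(z)$ and $Y$ converge. By \eqref{apriori} and the continuity of $\vfi$ on $\mathcal D$, the limit of $y(z)$ is a nonzero fixed point of the limiting map $f_z$. It lies in $\Sigma$ by \eqref{claim}, which proves (i). If $\eps\to0$, the limit of $Y$ is also a fixed point, and it is nonzero because $\Re\vfi>0$. The two limits coincide by \eqref{claim}, which proves (ii).

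In case (B) we may assume that $K\subset(0,\infty)$, since $F_p(-\bar w,\bar y)=\overline{F_p(w,y)}$. For $Y\in\Sb^N$, let $Y^n$ be its $n$-th iterate under $\Phi_z$. Then $\|Y^1\|_\infty\le R$. By \eqref{invariance}, $Y^2\in\Delta^N$ and $|Y^2_i|\ge c$. By \eqref{inside}, there is $c_0>0$ such that for $n\ge3$ the vector $Y^n$ belongs to the convex set
$$\mathcal K=\{Y\in\Delta^N:\ \dd(Y_i)\ge c_0\text{ for all }i\}.$$
In particular $y(z)\in\mathcal K$, which is (i).

Give a path in $(\Delta\cap\Sigma)^N$ the length $\int\max_i\big(|Y_i'(t)|/\dd(Y_i(t))\big)dt$, and let $D$ be the associated distance. By \eqref{schur}, $\Phi_z$ maps this set into itself and multiplies $D$ by at most $\kappa$. We have $D\ge c\|\cdot\|_\infty$ because $\dd$ is bounded on $\Delta$. Using segments, we also have $D\le C\|\cdot\|_\infty$ on $\mathcal K$. Therefore
$$\|Y^3-y\|_\infty\le C\,D(Y^3,y)\le\frac C{1-\kappa}D(Y^3,Y^4)\le C\|Y^3-Y^4\|_\infty .$$
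Since $\Phi_z$ is Lipschitz on bounded sets, it follows that $\|Y-y\|_\infty\le C_M\|Y-Y^1\|_\infty$.
\end{proof}

\section{The local law}\label{sec:local}

\subsection{Main result}
In this section, \emph{the law of $x$ is symmetric} and satisfies \eqref{tail}. We say that it is \emph{regular} if, for some $c,u_0>0$, it dominates the measure
\begin{equation}\label{regular}
c\,u^{-1}\,\Pp(|x|\ge u)\,1_{u\ge u_0}\,du .
\end{equation}
Let $\mathcal N_I$ be the number of eigenvalues of $H$ in an interval $I$. Let $q\le N$ be the number of distinct rows of the matrix $(\sigma_{ij})$.

\begin{Th}\label{thL}
Assume {\rm(D)} or {\rm(B)}, and let $\mu$ be as in Section \ref{sec:stab}. For every $\delta>0$ there are $c,C>0$ such that, for all $N$ and all intervals $I\subset K$ with $|I|\ge(\log N)^4/N$,
\begin{equation}\label{locallaw}
\Pp\Big(\big|\mathcal N_I-N\mu(I)\big|>\delta N|I|\Big)\le Cq\,e^{-cN|I|}.
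\end{equation}
If the law of $x$ is regular, \eqref{locallaw} holds for all intervals $I\subset K$.
\end{Th}

By Proposition \ref{stab}(i), $\mu(I)$ is comparable to $|I|$, so that \eqref{locallaw} bounds the relative error. We first estimate Laplace transforms of quadratic forms, then integrate the resolvent over one row, and finally prove concentration.

\subsection{Quadratic forms in heavy tailed variables}

\begin{lem}\label{quad}
Fix $M\ge1$ and let $1\le L\le N$. Let $B$ be a complex symmetric $N\times N$ matrix, whose real part is positive semidefinite, with $\sum_{k,l}|B_{kl}|^2\le MN^2/L$. Let $\xi_1,\dots,\xi_N$ be independent copies of $x/a_N$, and set
$$\chi(t)=\E\exp\Big(-t\sum_{k,l}B_{kl}\xi_k\xi_l\Big).$$

{\rm(i)} Suppose that $\langle|B_{kk}|^\gamma\rangle\le M$. Given $t_0,\eps>0$, for $L$ large enough,
$$\Big|\chi(t)-\exp\big(-t^\beta\Gamma(1-\beta)\langle B_{kk}^\beta\rangle\big)\Big|\le\eps,\qquad0\le t\le t_0 .$$

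{\rm(ii)} Suppose that $1/M\le|B_{kk}|\le M$ for at least $N/M$ indices $k$. For $L$ large enough,
$$|\chi(t)|\le C\exp\big(-c\min(t^{\beta/4},L^{1/3})\big),\qquad1\le t\le N .$$

{\rm(iii)} If, in {\rm(ii)}, the law of $x$ is regular, then $|\chi(t)|\le Ct^{-2}$ for $1\le t\le N^2$.

\noindent The thresholds and the constants do not depend on $N$ and $B$.
\end{lem}

\begin{proof}
(i) Note that $N\ge L$ is large. By \eqref{rv1}, the probability that some $|\xi_k|$ exceeds $R$ is at most $2R^{-\alpha}$. The variables truncated at $R$ are centered, so for them the second moment of $\sum_{k\neq l}B_{kl}\xi_k\xi_l$ is at most $C_R/L$. We have $|e^{-a}-e^{-b}|\le\min(2,|a-b|)$ on the closed right half-plane. Taking first $R$ and then $L$ large, we may therefore replace $\chi(t)$ by $\prod_k\E e^{-tB_{kk}\xi^2}$.

The factors have modulus at most one. By \eqref{rv3}, deleting those with $|B_{kk}|>R$ changes the product by at most
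$$C\langle|B_{kk}|^{\beta_1}1_{|B_{kk}|>R}\rangle\le CR^{\beta_1-\gamma}.$$
The same bound holds for their contribution to $\langle B_{kk}^\beta\rangle$. For the remaining factors we apply \eqref{rv2}.

\smallskip
The proofs of (ii) and (iii) rest on the selection of a few weakly coupled variables. Let $J$ be the set of indices in the hypothesis of (ii). Let $\tau>0$ and an integer $n\ge1$ satisfy
\begin{equation}\label{ntau}
n\le\tau^2L/(16M^3),\qquad n\le|J|/8 .
\end{equation}
Suppose that the indices are declared \emph{active} independently, with probability $\pi_0$. We claim that, outside an event of probability
\begin{equation}\label{failure}
n\exp\big(-\pi_0|J|/(4n)\big),
\end{equation}
there are $n$ active indices in $J$ such that $|B_{kl}|\le\tau$ for any two of them.

Call $k\ne l$ neighbours if $|B_{kl}|>\tau$. There are at most $MN^2/(\tau^2L)$ ordered pairs of neighbours. By \eqref{ntau}, the set $J'$ of indices of $J$ with at most $|J|/(8n)$ neighbours has at least $|J|/2$ elements. The active set stochastically contains the union of $n$ independent Bernoulli subsets with parameter $\pi_0/n$. From each of them in turn, try to pick an element of $J'$ which is neither equal to, nor a neighbour of, those already picked. There are at least $|J|/4$ candidates at each step, which proves the claim.

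In what follows, we choose such $n$ indices as a function of the active set. We then condition on the active set and on all the variables which were not chosen.

\smallskip
(ii) Let $r=(10Mt)^{-1/2}$, and declare $k$ active if $r\le|\xi_k|\le2r$. Since $t\le N$, \eqref{rv4} applies and gives $N\pi_0\ge ct^{\beta/2}$. After conditioning, the chosen variables $u_k=\xi_k/r$ are independent and symmetric, with $1\le|u_k|\le2$. The events $|u_k|\le6/5$ and $|u_k|\ge9/5$ have probabilities bounded below. The exponent is $-P(u)$, where
$$P(u)=P_0+\sum_k(a_ku_k^2+b_ku_k)+P_1(u),\qquad P_1(u)=\sum_{k\ne l}a_{kl}u_ku_l .$$
Here $\Re P\ge0$ on $\R^n$, $(10M^2)^{-1}\le|a_k|\le1/10$, and $|a_{kl}|\le\tau$. Nothing is known about the $b_k$.

Put $f_k(u)=e^{-a_ku^2-b_ku}$ and $M_k=\max_{1\le|u|\le2}|f_k(u)|$. We first show that
\begin{equation}\label{single}
|\E f_k(u_k)|\le(1-c_1)M_k
\end{equation}
for some $c_1\in(0,1/2)$ which does not depend on $b_k$. Multiply $f_k$ by a constant to get a function $f$ with maximal modulus one and $\E f(u_k)=1-\eps\ge0$. Then $\E|f(u_k)-1|^2\le2\eps$, and by symmetry
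$$\E|f(u_k)f(-u_k)-1|\le2\sqrt{2\eps}.$$
The product $f(u)f(-u)$ is a constant multiple of $e^{-2a_ku^2}$. If $\eps$ is small, there are thus $u\in[1,\frac65]$ and $v\in[\frac95,2]$ with $|e^{-2a_k(v^2-u^2)}-1|\le C\sqrt\eps$. The modulus of this exponent lies between $(10M^2)^{-1}$ and $3/5$. Hence $\eps$ is bounded below, and \eqref{single} follows.

Now expand $e^{-P_1}$ in its Taylor series. The power $P_1^j$ is a sum of at most $n^{2j}$ monomials, each of which involves at most $2j$ variables and has modulus at most $(4\tau)^j$. We apply \eqref{single} to the other variables, and get
$$|\E e^{-P}|\le|e^{-P_0}|\prod_kM_k\ \sum_{j\ge0}\frac{(4n^2\tau)^j}{j!}(1-c_1)^{n-2j}.$$
Moreover $|e^{-P_0}|\prod_kM_k\le e^{4n^2\tau}$, because $\Re P\ge0$ and $|P_1|\le4n^2\tau$. Altogether,
$$|\E e^{-P}|\le\exp(-c_1n+20n^2\tau).$$
Take $\tau=c_1/(40n)$ and $n=\lfloor c_2\min(t^{\beta/4},L^{1/3})\rfloor$, with $c_2$ so small that \eqref{ntau} holds. If $n=0$ there is nothing to prove. Otherwise, the last bound and \eqref{failure} are both at most $Ce^{-cn}$.

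\smallskip
(iii) Let $r=t^{-1/4}$, and let $U$ have a fixed $C^\infty$ density supported in $[1,2]$. By \eqref{regular} and \eqref{rv4}, the law of $\xi$ dominates $\pi_0$ times the law of $rU$, with $N\pi_0\ge ct^{\beta/4}$. Declare $k$ active if $\xi_k$ is drawn from this component. Take $n=8$ and $\tau=1/(16M)$. Then \eqref{ntau} holds for large $L$, and \eqref{failure} is at most $Ct^{-2}$.

It remains to bound $\int e^{-P(u)}f(u)du$, where $f\in C_c^\infty(\R^8)$ is fixed and $P$ is a polynomial of degree two with $\Re P\ge0$. The matrix $A$ of its quadratic part is $\sqrt t$ times a submatrix of $B$, and diagonal dominance gives $|\det A|\ge ct^4$. By adding $\eps|u|^2$ to $P$ and letting $\eps\to0$, we may assume that $\Re A$ is positive definite. For $\lambda\in\R^8$, let $u_*=v+iw$ be the critical point of $P_\lambda(u)=P(u)-i\lambda\cdot u$. Then $P_\lambda(u_*)=P_\lambda(v)+w\cdot Aw$ has nonnegative real part. The Gaussian integral therefore satisfies
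$$\Big|\int e^{-P_\lambda(u)}du\Big|=\pi^4|\det A|^{-1/2}\,|e^{-P_\lambda(u_*)}|\le Ct^{-2}.$$
We conclude by Fourier inversion for $f$.
\end{proof}

\subsection{Integration over one row}
Let $z=E+i\eta$, with $E\in K$ and $0<\eta\le1$, and put $L=N\eta$. We say that $z$ is \emph{admissible} if $L\ge(\log N)^{7/2}$, or if the law of $x$ is regular.

Let $G=(H-z)^{-1}$, $g_k=-iG_{kk}$ and $\g=(g_1,\dots,g_N)$. Let $G^{(j)}$ be the resolvent of $H$ with its $j$-th row and column removed, completed by zeros, and let $\g^{(j)}$ be the corresponding vector. These vectors belong to $\mathcal H=\{\g\in\C^N:\Re g_k\ge0\text{ for all }k\}$, which we endow with the distance $\langle|g_k-g_k'|\rangle$. Recall the identities
\begin{equation}\label{ward}
G_{kk}-G_{kk}^{(j)}=\frac{G_{kj}^2}{G_{jj}},\qquad\sum_k|G_{kj}|^2=\frac{\Im G_{jj}}\eta .
\end{equation}
They give the deterministic bound
\begin{equation}\label{minor}
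\langle|g_k-g_k^{(j)}|\rangle\le1/L .
\end{equation}
For any $\g\in\mathcal H$, define
$$Y_i(\g)=\frac{\Gamma(1-\beta)}N\sum_ks_{ik}\,g_k^\beta\ \in\Sb,$$
and let $\Omega_M=\Omega_M(\eta)$ be the set of $\g\in\mathcal H$ such that
$$\langle\Re g_k\rangle\le M,\qquad\langle|g_k|^\gamma\rangle\le M,\qquad|Y_i(\g)|+\eta\ge1/M\quad\text{for all }i .$$
Since $\langle|g_k^p-(g'_k)^p|\rangle\le C\langle|g_k-g_k'|\rangle^p$ for $0<p\le1$, all these quantities are uniformly continuous on $\mathcal H$, with a modulus independent of $N$. On $\Omega_M$, the pair $(z-d_j,Y_j(\g))$ stays in a fixed compact subset of $\mathcal D$. Thus $F_p(z-d_j,Y_j(\g))$ is bounded and uniformly continuous there.

We denote by $\E_j$ the expectation over the $j$-th row and column of $H$.

\begin{lem}\label{row}
Given $M$ and $\eps>0$, there is $L_0$ such that, if $z$ is admissible, $L\ge L_0$ and $\g^{(j)}\in\Omega_M$, then
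$$\big|\E_jg_j^p-F_p(z-d_j,Y_j(\g^{(j)}))\big|\le\eps,\qquad p\in\{\beta,\gamma,1\}.$$
\end{lem}

\begin{proof}
Set $B_{kl}=-i\sigma_{jk}\sigma_{jl}G^{(j)}_{kl}$ and $\xi_k=x_{jk}/a_N$. The Schur complement formula reads $1/g_j=-i(z-H_{jj})+\sum_{k,l}B_{kl}\xi_k\xi_l$. Hence
$$\E_jg_j^p=\frac1{\Gamma(p)}\int_0^\infty t^{p-1}e^{it(z-d_j)}\,\E[e^{-it\sigma_{jj}\xi}]\,\chi(t)\,dt .$$
The real part of $B$ is positive semidefinite. By \eqref{ward} for the minor, $\sum|B_{kl}|^2\le\Lambda^4MN^2/L$. Furthermore, $\langle|B_{kk}|^\gamma\rangle\le C$ and $\Gamma(1-\beta)\langle B_{kk}^\beta\rangle=Y_j(\g^{(j)})$. By Lemma \ref{quad}(i), for each fixed $t_0$, the integral over $[0,t_0]$ is arbitrarily close to the corresponding part of \eqref{Fp} when $L$ is large. The rest of \eqref{Fp} is small for large $t_0$, since $|Y_j|+\eta\ge1/M$. It remains to see that
$$\int_{t_0}^\infty e^{-t\eta}|\chi(t)|\,dt$$
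is small when $t_0$ and $L$ are large.

This is clear if $\eta\ge1/(2M)$. Otherwise $|Y_j|\ge1/(2M)$, so that $\langle|B_{kk}|^\beta\rangle\ge c$. As $\langle|B_{kk}|^\gamma\rangle\le C$, the hypothesis of Lemma \ref{quad}(ii) holds with a larger constant $M$. Splitting at $t=N$, we bound the integral by
$$C\int_{t_0}^\infty e^{-ct^{\beta/4}}dt+CNe^{-cL^{1/3}}+Ne^{-L}.$$
This is small when $L\ge(\log N)^{7/2}$. For a regular law we split at $t=N^2$ instead, and Lemma \ref{quad}(iii) gives the bound $C/t_0+Ne^{-N}$.
\end{proof}

\subsection{Concentration}
Let $p\in\{\beta,\gamma,1\}$ and $b\in[-1,1]^N$. Let $\omega\in\{1,i\}$, with $\omega=1$ if $p=1$. Set
$$Z(\g)=\frac1N\sum_jb_j\,\Re\Big(\omega\big[g_j^p-F_p(z-d_j,Y_j(\g))\big]\Big).$$
As in \cite{Ch}, we test $Z$ against an exponential weight which depends weakly on each row.

\begin{lem}\label{conc}
Given $M$ and $\delta>0$, there are $c,L_0>0$ such that, if $z$ is admissible and $L\ge L_0$,
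$$\Pp\big(\g\in\Omega_M,\ Z(\g)\ge\delta\big)\le2e^{-cL}.$$
\end{lem}

\begin{proof}
Let $\mathcal A=\Omega_M\cap\{Z\ge\delta\}$, which we may assume nonempty. By uniform continuity, there is $r>0$, depending only on $M$ and $\delta$, such that the points of $\mathcal H$ within distance $3r$ of $\mathcal A$ belong to $\Omega_{2M}$ and satisfy $Z\ge\delta/2$. Take $L\ge1/r$. Let $D$ and $D_j$ be the distances from $\g$ and $\g^{(j)}$ to $\mathcal A$. For $\lambda\in(0,1]$, put
$$W=(e^{-\lambda LD}-e^{-\lambda Lr})_+,\qquad W_j=(e^{-\lambda LD_j}-e^{-\lambda Lr})_+ .$$
By \eqref{minor}, $|D-D_j|\le1/L$, and so $|W-W_j|\le2\lambda e^{-\lambda LD_j}$.

Write $X_j=\Re(\omega g_j^p)$. Let $U_j$ and $U_j'$ be the values of $\Re(\omega F_p(z-d_j,Y_j(\cdot)))$ at $\g$ and at $\g^{(j)}$. Then
$$W(X_j-U_j)=W_j(X_j-U_j')+W_j(U_j'-U_j)+(W-W_j)(X_j-U_j).$$
All terms vanish if $D_j>2r$. If $D_j\le2r$, both $\g$ and $\g^{(j)}$ belong to $\Omega_{2M}$. In that case, for any $\eps>0$ and $L$ large, we have $|\E_jX_j-U_j'|\le\eps$ by Lemma \ref{row}, and $|U_j-U_j'|\le\eps$ by \eqref{minor}. Our choice of $\omega$ ensures that $|X_j|\le C\Re g_j^p$, so Lemma \ref{row} also gives $\E_j|X_j-U_j|\le C$. The variables $D_j$, $W_j$ and $U'_j$ do not depend on the $j$-th row. Therefore
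$$\big|\E[W(X_j-U_j)]\big|\le(2\eps+C\lambda)\,\E e^{-\lambda LD_j}\le3(2\eps+C\lambda)\,\E e^{-\lambda LD}.$$
Fix $\eps$ and $\lambda$ such that the last factor $3(2\eps+C\lambda)$ is at most $\delta/4$. Averaging over $j$ with the weights $b_j$, we get
$$\frac\delta2\,\E W\le\E[WZ]\le\frac\delta4\big(\E W+e^{-\lambda Lr}\big).$$
Hence $\E W\le e^{-\lambda Lr}$, and $\Pp(\g\in\mathcal A)\le\E e^{-\lambda LD}\le2e^{-\lambda Lr}$.
\end{proof}

We remove the condition $\g\in\Omega_M$ by halving $\eta$ repeatedly, a form of the bootstrap of \cite{ESY} which is used in \cite{BKY}.

\begin{propo}\label{stieltjes}
For every $\delta>0$ there are $c,C>0$ such that, for all admissible $z$,
$$\Pp\Big(\Big|\frac1N\Im\operatorname{Tr}G-\Im m(z)\Big|>\delta\Big)\le Cq\,e^{-cN\eta}.$$
\end{propo}

\begin{proof}
By increasing $C$, we may assume that $N\eta$ is large. Let $\mathcal G(\eta)$ be the event
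$$\|Y(\g)-y(z)\|_\infty\le\delta,\qquad\big|\Re\langle g_j^p-F_p(z-d_j,y_j(z))\rangle\big|\le\delta\quad(p=\gamma,1).$$
On this event the desired estimate holds, since $\Re g_j=\Im G_{jj}$.

Apply Lemma \ref{conc}, with a small parameter in place of $\delta$, to the following $4q+4$ functions $Z$. First take $p=\beta$, $\omega\in\{1,i\}$ and $b_j=\pm s_{ij}/\Lambda^\alpha$, for each distinct row $i$; these control $\|Y(\g)-\Phi_z(Y(\g))\|_\infty$. Then take $p\in\{\gamma,1\}$, $\omega=1$ and $b=\pm(1,\dots,1)$. By Proposition \ref{stab}(ii) and the continuity of $F_p$, we obtain for each $M$
\begin{equation}\label{step}
\Pp\big(\g\in\Omega_M(\eta)\text{ and }\mathcal G(\eta)\text{ fails}\big)\le Cq\,e^{-cN\eta}.
\end{equation}

By \eqref{ward}, $|\partial_\eta g_k|\le\eta^{-1}\Re g_k$. So $|g_k|$ and $\Re g_k$ change by a factor at most two when $\eta$ is halved. Moreover $|g_k|^\gamma\le C\Re g_k^\gamma$, and $|Y_i(\g)|$ is comparable to $N^{-1}\sum_ks_{ik}|g_k|^\beta$ by \eqref{cone}. In view of Proposition \ref{stab}(i), there is thus $M$ such that, for all small $\delta$,
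$$\mathcal G(\eta)\quad\Longrightarrow\quad\g(E+i\eta/2)\in\Omega_M(\eta/2).$$
We may take $M\ge2$. Then $\g\in\Omega_M(\eta)$ always holds for $\eta\ge1/2$, because $|g_k|\le1/\eta$. It remains to sum \eqref{step} over the heights $\eta,2\eta,4\eta,\dots$ which do not exceed one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thL}]
By cutting $I$ into boundedly many equal pieces, we may assume that its length $\ell$ is at most one. Let $a,b$ be its endpoints. Fix a large integer $n$, and put $\eta=\ell/n^2$ and $\eta'=\ell/n$. We may assume that $N$ is large, so that the points of $I+i[\eta,\ell]$ are admissible. Let $P_\eta$ be the Poisson kernel. We have
$$|1_I-P_\eta*1_I|(t)\le C\sum_{e\in\{a,b\}}\frac{\eta'^2}{(t-e)^2+\eta'^2}+\frac Cn\,\frac{\ell^2}{(t-a)^2+\ell^2}.$$
Indeed, the left hand side is always at most one. It is at most $C\eta/\eta'$ at distance more than $\eta'$ from the endpoints, and at most $C\eta\ell/(t-a)^2$ if $|t-a|>2\ell$. Consequently, for a probability measure $\tau$ with Stieltjes transform $m_\tau$,
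$$\Big|\tau(I)-\frac1\pi\int_I\Im m_\tau(E+i\eta)\,dE\Big|\le\frac{C\ell}n\max_{z\in\{a+i\eta',\,b+i\eta',\,a+i\ell\}}\Im m_\tau(z).$$

Apply Proposition \ref{stieltjes}, with accuracy $1/n$, at these three points and on a grid of mesh $\eta/n$ in $I+i\eta$. There are $O(n^3)$ points, so the probability of an exception is at most $Cqe^{-cN\ell}$. The function $E\mapsto\log\Im m_\tau(E+i\eta)$ is $1/\eta$-Lipschitz, and $\Im m\le C$. Outside the exceptional event, $|N^{-1}\Im\operatorname{Tr}G-\Im m|\le C/n$ on the whole segment $I+i\eta$. The last display, used for $\mu$ and for the spectral measure of $H$, then gives $|\mathcal N_I-N\mu(I)|\le CN\ell/n$, with $C$ independent of $n$. We choose $n\ge C/\delta$.
\end{proof}

\subsection{Examples}
\begin{enumerate}
\item For L\'evy matrices, $q=1$ and $\mu=\mu_\alpha$. Symmetric stable, Student and Pareto laws of index $\alpha$ are regular. For these entries, every $\alpha\in(0,2)$ and every bounded sequence of intervals $I_N$ with $N|I_N|\to\infty$,
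$$\frac{\mathcal N_{I_N}}{N\mu_\alpha(I_N)}\longrightarrow1\quad\text{in probability.}$$
Thus the local law of \cite[Theorem 1.1]{BG1} holds without exceptional energies, in particular at a mobility edge, and on the best possible scale. Indeed $\mathcal N_I$ is an integer, so the conclusion fails whenever $N\mu_\alpha(I_N)$ tends to a non-integer. The same holds, with $\mu$ in place of $\mu_\alpha$, after adding any bounded diagonal matrix.

\item For the singular values of a rectangular matrix with comparable dimensions, we are in case (B) with $q=2$. The conclusion of the first example holds on compact subsets of $(0,\infty)$, and the law of the squared singular values is that of Corollary \ref{cov}.

\item The profile $\sigma_{ij}=1_{|i-j|\le bN}$, $b>0$, satisfies (B). For any profile satisfying (B) and regular entries, a union bound shows that, with probability tending to one, every subinterval of $K$ of length $C\log N/N$ contains an eigenvalue.

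\item Let $x$ take integer values, with $\Pp(x=k)$ proportional to $(1+|k|)^{-1-\alpha}$. This law is not regular. In both cases (D) and (B), Theorem \ref{thL} and a union bound still give the local law, simultaneously for all subintervals of $K$ of length at least $(\log N)^5/N$.
\end{enumerate}

\begin{rmq}
We do not know whether the logarithmic factor is needed for laws which are not regular. The symmetry of the entries enters only through Lemma \ref{quad}, and plays no role in Section \ref{sec:density}. We have not treated the model in which a nonconstant profile and a diagonal perturbation are present together.
\end{rmq}

\end{document}
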